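\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\renewcommand{\O}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Nrp}{\operatorname{Nrp}}
\newcommand{\pf}{\operatorname{pf}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\fm}[1]{\langle #1\rangle}

\title{Good reduction of orthogonal and symplectic groups over two-dimensional global fields}
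\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be the function field of a curve over a number field, or of a surface over a finite field of odd characteristic. We show that only finitely many simple $K$-groups of type $C_n$, or of non-trialitarian type $D_n$, have good reduction at a given divisorial set of places. This is the finiteness conjecture of Chernousov, Rapinchuk and Rapinchuk for these types, which was known when the underlying algebra has index at most two. It implies that the genus of such a group is finite. We deduce it from the finite generation of the unramified Witt group of an algebra with involution of the first kind.
\end{abstract}

\section{Introduction}

Let $K$ be a two-dimensional global field of characteristic different from $2$, that is, the function field of a curve over a number field or of a surface over a finite field. Let $V$ be the set of points of codimension one of a normal integral scheme of finite type over $\Z$ with function field $K$. A reductive $K$-group has good reduction at $x\in V$ if, over the completion $K_x$, it extends to a reductive group scheme over the valuation ring $\O_x$. Chernousov, Rapinchuk and Rapinchuk conjecture that only finitely many $K$-forms of a given group have good reduction at all $x\in V$, provided that the characteristic is good for the group. The conjecture is made for all finitely generated fields; see the surveys \cite{RR,R}.

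Inner forms of type $A_n$ are covered by the finiteness of the unramified Brauer group \cite{CRR0}. Over two-dimensional global fields, finiteness was proved in \cite{CRR1} for spinor groups of quadratic forms, for special unitary groups of hermitian forms over quadratic extensions and quaternion algebras, and for type $G_2$. Srinivasan \cite{Sr} added skew-hermitian forms over quaternion algebras. These proofs pass to quadratic forms and use the Milnor conjecture. Our aim is to remove the restriction on the index of the algebra.

\begin{theorem}\label{groups}
Up to isomorphism, only finitely many absolutely almost simple $K$-groups of each of the following types have good reduction at all $x\in V$:

1) $B_n$, $C_n$ and $D_n$, excluding trialitarian forms of $D_4$;

2) $A_n$, if $n+1$ is invertible in $K$ and not divisible by $4$.
\end{theorem}

The genus of $G$ is the set of isomorphism classes of inner forms of $G$ which have the same isomorphism classes of maximal $K$-tori as $G$.

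\begin{corollary}\label{genus}
A group $G$ of one of these types has finite genus. If $G$ is adjoint, then $H^1(K,G)\to\prod_{x\in V}H^1(K_x,G)$ has finite fibers.
\end{corollary}

We do not prove the conjecture for the remaining outer forms of type $A_n$, for trialitarian groups, or for the types $F_4$, $E_6$, $E_7$ and $E_8$.

Theorem \ref{groups} comes from a statement on Witt groups. By a \emph{model} of $K$ we mean a regular integral affine scheme $\U$ of finite type over $\Z[\frac12]$ with function field $K$. Let $(A,\sigma)$ be a central simple algebra with involution over $K$; if $\sigma$ is unitary, this means that $K$ is the field of invariants in the center. On a small enough model, $(A,\sigma)$ extends to an Azumaya algebra with involution $\A$, with \'etale center. A choice of uniformizers then gives a residue map
$$\partial: W(A,\sigma)\longrightarrow\bigoplus_{x\in\U^{(1)}}W(\A(x),\sigma).$$

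\begin{theorem}\label{witt}
If the exponent of $A$ is not divisible by $4$, in particular if $\sigma$ is of the first kind, then $\ker\partial$ is finitely generated.
\end{theorem}

The proof starts with the symplectic case, where we also need the cokernel.

\begin{theorem}\label{symp}
If $\sigma$ is symplectic, then $\ker\partial$ and $\coker\partial$ are finitely generated.
\end{theorem}

To prove Theorem \ref{symp} over a number field $k$, we first classify symplectic forms over the completions of $k$. We then approximate local solutions of the relevant equations. The approximate solution has an error, but the error can be made small wherever $A$ is not split, and Kato's Hasse principle \cite{Ka} shows that such an error is harmless. To pass to Theorem \ref{witt} we use induction on the number of quaternion symbols in the class of $A$. The unitary Witt group of $A\otimes K(\sqrt d)$ does not change when a symbol $(d,b)$ is removed from $A$, and Lewis's exact sequence \cite{Le} compares it with the orthogonal and symplectic Witt groups of both algebras.

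Induction along such sequences goes back to Bayer-Fluckiger and Parimala \cite{BP}. Parimala and Preeti \cite{PP} proved Hasse principles over $k(C)$ for classical groups defined over $k$. For classification results over non-dyadic $p$-adic curves see Preeti \cite{Pr} and Hu \cite{Hu}. Our use of strong approximation away from one place is modeled on Salberger's device \cite{Sa}.

\medskip
{\bf All fields and residue fields of models have characteristic different from $2$.} We write $H^i(F)=H^i(F,\Z/2)$, and $I^nF$ for the powers of the fundamental ideal in the Witt ring of $F$.

\section{Witt groups}

We refer to \cite{Sc,KMRT} for hermitian forms and to \cite{EKM} for quadratic forms. Let $W^\epsilon(A,\sigma)$ be the Witt group of $\epsilon$-hermitian forms, and let $\fm s$ be the form on $A^N$ with Gram matrix $s$. By Witt cancellation, forms of the same rank with the same class are isometric. Up to Morita equivalence, the Witt group depends only on the Brauer class and on the type, which is orthogonal, symplectic or unitary. Changing the sign of $\epsilon$ interchanges the first two types. A Morita equivalence over $K$ extends to a small enough model.

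Let $\Lambda$ be an Azumaya algebra with involution over a complete discrete valuation ring in which $2$ is a unit, with uniformizer $\pi$. Every form $h$ over $\Lambda[1/\pi]$ can be written as $h_1\perp\pi h_2$ with $h_i$ unimodular. The classes of the reductions $\bar h_i$ depend only on the class of $h$, and a unimodular form is determined by its reduction; see \cite{La} for division algebras, to which Morita theory reduces. By definition, $\partial h=\bar h_2$. Thus $\partial h=0$ if and only if $h$ is isometric to a unimodular form, and unimodular forms which are isometric over $\Lambda[1/\pi]$ are isometric over $\Lambda$.

By Jacobson's theorem, a hermitian form $\fm{a_1,\dots,a_r}$ over a quaternion division algebra $D$ with its canonical involution is determined by the quadratic form $n_D\otimes\fm{a_1,\dots,a_r}$, where $n_D$ is the norm form. This describes the symplectic Witt group of an algebra over a global field. It is zero if the algebra is split. Otherwise a class is determined by the parity of its rank over $D$ and by its signatures at the real places where $D$ is not split. In particular this group is finitely generated, so \emph{Theorem \ref{symp} does not depend on the model}. Since $\ker\partial$ grows when $\U$ shrinks, it suffices to prove Theorem \ref{witt} for all small enough models.

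We use two known finiteness statements. The group $\Pic\U$ is finitely generated, hence zero for small $\U$. For every $i$, the subgroup $H^i(K)_\U$ of classes unramified at all $x\in\U^{(1)}$ is finite \cite{CRR1}.

\begin{lemma}\label{split}
The kernel of $\partial$ on $W(K)$ is finitely generated.
\end{lemma}

\begin{proof}
By the Milnor conjecture, the graded pieces of $\ker\partial$ for the filtration by the $I^iK$ embed into the groups $H^i(K)_\U$. Since $K(\sqrt{-1})$ has $2$-cohomological dimension $3$, the group $I^4K$ is torsion free, so its elements are determined by their signatures. The signature of an unramified form is constant on each of the finitely many components of $\U(\R)$.
\end{proof}

\subsection{Quadratic extensions}

Let $(A,\sigma)$ be of the first kind over a field $F$, let $L=F[\lambda]$ with $\lambda^2=d\in F^\times$, and put $B=A\otimes L$. For $\eta=\pm1$ let $\sigma_\eta$ be the extension of $\sigma$ to $B$ with $\sigma_\eta(\lambda)=\eta\lambda$. Denote extension of scalars by $i$. For a form $h=h_0+\lambda h_1$ over $B$, put $\rho(h)=h_1$. The following is a version of Lewis's sequence.

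\begin{lemma}\label{lewis}
If $L$ is a field, then the following sequence is exact:
$$W^\epsilon(A,\sigma)\xrightarrow{i}W^\epsilon(B,\sigma_\eta)\xrightarrow{\rho}W^{\epsilon\eta}(A,\sigma)\xrightarrow{i}W^{\epsilon\eta}(B,\sigma_{-\eta}).$$
\end{lemma}

\begin{proof}
For a form $g$ on $P$, the submodule $P\subset P\otimes L$ is a Lagrangian of $\rho i(g)$. Conversely, let $h$ be anisotropic and let $N$ be a Lagrangian of $\rho(h)$. Then $h|_N$ has values in $A$ and is non-degenerate. The natural map from $i(h|_N)$ to $h$ preserves the forms, hence is injective, and it is bijective by dimension.

If $g=\rho(h)$ is a form on $P$, then multiplication by $\lambda$ is an endomorphism $J$ of $P$ with
\begin{equation}\label{J}
J^2=d,\qquad g(Jx,y)=\eta\, g(x,Jy).
\end{equation}
The operator $J\otimes\lambda^{-1}$ has square $1$ and is skew-adjoint for $i(g)$, so its eigenspaces are Lagrangians. Conversely, let $g$ be anisotropic and let $N$ be a Lagrangian of $i(g)$. Then $N\cap P=0$, so $N=\{x\lambda-Jx: x\in P\}$ for some $A$-linear $J$. Stability under $\lambda$ and isotropy of $N$ give \eqref{J}. Now $h(x,y)=g(x,Jy)+\lambda g(x,y)$ is an $\epsilon$-hermitian form over $(B,\sigma_\eta)$ with $\rho(h)=g$.
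\end{proof}

For $\sigma$ orthogonal we obtain an exact sequence
\begin{multline}\label{five}
W^-(B,\sigma_+)\to W^-(A,\sigma)\to W^-(B,\sigma_-)\\
\to W^+(A,\sigma)\to W^+(B,\sigma_+).
\end{multline}
The first two terms are symplectic, the third is unitary, and the last two are orthogonal. The sequence is also exact if $L=F\times F$, because then the third term is zero, the first map is surjective, and the last map is injective.

\subsection{The Pfaffian}\label{pfaff}

Let $\sigma$ be symplectic and let $\alpha\in H^2(F)$ be the class of $A$. The reduced characteristic polynomial of a symmetric element $s\in M_N(A)$ is the square of its Pfaffian polynomial. The Pfaffian norm satisfies
$$\Nrp(1)=1,\quad \Nrp(s)^2=\Nrd(s),\quad \Nrp(\sigma(x)sx)=\Nrd(x)\Nrp(s).$$
By Morita equivalence we may assume that $\sigma$ is hyperbolic, and \emph{we do so whenever we discuss symplectic forms}. For an extension $E$ of $F$, let $S(E)\subset W(A_E,\sigma)$ be the subgroup of classes $\fm s$. The Pfaffian norm induces a homomorphism
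$$\pf:S(E)\longrightarrow E^\times/\Nrd(A_E^\times).$$
The class $(\pf h)\cup\alpha\in H^3(E)$ is the discriminant studied in \cite{BMT}.

If $A_E$ is split, then $S(E)=0$. Otherwise let $D$ be the division algebra in its class, $\theta$ a symplectic involution of $D$, and $q$ the Pfaffian norm of $(D,\theta)$. Then $S(E)$ is the group of classes of even rank over $(D,\theta)$, and
$$\pf(\fm a-\fm b)=q(a)/q(b).$$

Suppose that $D$ is a quaternion algebra. Then $q$ is the identity of $E$, so $\pf$ is surjective. An element $f$ is a reduced norm if and only if $(f)\cup\alpha=0$. Jacobson's theorem embeds $S(E)$ into $I^3E$, and the Arason invariant of $h$ is $(\pf h)\cup\alpha$. Hence $\pf$ is injective if $I^4E=0$. Finally, if $E$ is complete for a discrete valuation and $D$ is unramified, then diagonalization gives
\begin{equation}\label{parity}
\rk\partial h\equiv\ord(\pf h)\pmod 2 .
\end{equation}

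\section{The local situation}

\subsection{Curves over local fields}

\begin{proposition}\label{local}
Let $F$ be the function field of a curve over a $p$-adic field, where $p=2$ is allowed, or of a surface over a finite field of odd characteristic. Then every $f\in F^\times$ is the Pfaffian norm of a symmetric element of $A$, and a class $h\in S(F)$ with $(\pf h)\cup\alpha=0$ is zero.
\end{proposition}

\begin{proof}
We use the following properties of $F$.
\begin{enumerate}
\itemsep0em
\item[(i)] Two quadratic forms in at least $17$ variables have a common non-trivial zero. In particular, $u(F)\le8$.
\item[(ii)] $I^4F'=0$ for all finite extensions $F'$ of $F$.
\item[(iii)] Algebras of exponent $2$ have index at most $4$.
\end{enumerate}
Over a finite field, (i) holds because $F$ is $C_3$. Over a $p$-adic field it follows from the Amer--Brumer theorem and Leep's theorem that $u(F(t))=16$ \cite{Lp}. Property (ii) holds because $F$ has cohomological dimension $3$. Property (iii) is due to Saltman \cite{Sal} for odd $p$, to Parimala--Suresh \cite[Thm.\ 3.6]{PS} for $p=2$, and to Lieblich \cite{Li} over finite fields.

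By \S\ref{pfaff} we can assume that $D$ has degree $4$. Then $q$ is an anisotropic quadratic form on the six-dimensional space of symmetric elements. For $c\in F^\times$, the form $cq\perp-q$ has Witt index at least $2$ by (i). Choose an isotropic vector $(a,a')$, so that $q(a')=cq(a)\ne0$, and put
$$e(c)=\fm{a'}-\fm a\in S(F).$$
This class has rank two over $D$ and Pfaffian $c$. After adding a hyperbolic form and changing the basis, this proves the first statement.

We claim that $e(c)$ does not depend on $(a,a')$. Since the Witt index is at least $2$, any two isotropic vectors are orthogonal to a third one. So it suffices to compare $(a,a')$ with an isotropic vector $(b,b')$ orthogonal to it. Then $q(Xa'-b')=c\,q(Xa-b)$. The elements $z=a^{-1}b$ and $z'=a'^{-1}b'$ of $D$ are therefore roots of the same quadratic polynomial $q(Xa-b)/q(a)$. This polynomial is irreducible or a square, so $z$ and $z'$ are conjugate by the Skolem--Noether theorem. Replacing $a',b'$ by $\theta(x)a'x,\theta(x)b'x$ for a suitable $x$, we can assume that $z'=z$.

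Now $z$ and $m=a^{-1}a'$ commute, and both are fixed by the symplectic involution $\theta_a:x\mapsto a^{-1}\theta(x)a$. The centralizer $Q$ of a quadratic subfield $M$ fixed pointwise by $\theta_a$ is a quaternion algebra over $M$, on which $\theta_a$ is the canonical involution. It follows that $z$ and $m$ lie in one such field $M$. The form $\fm{1,-z,-m,mz}$ over $Q$ is hyperbolic by Jacobson's theorem and (ii). Extending scalars to $D$ and scaling by $a$, we see that $\fm{a,-b,-a',b'}$ is hyperbolic. This proves the claim.

Given $c$ and $c'$, the equations $q(a')=cq(a)$ and $q(a'')=c'q(a')$ have a non-trivial solution by (i). All three vectors are non-zero because $q$ is anisotropic. Hence $e$ is a homomorphism. It is surjective because the classes $\fm{a'}-\fm a$ generate $S(F)$, and it vanishes on reduced norms, as one sees by taking $a'=\theta(x)ax$. So $e$ induces an inverse of $\pf$.

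It remains to recall that if $D$ has exponent $2$ and index $4$, and $u(F)<12$, then every $f$ with $(f)\cup\alpha=0$ is a reduced norm \cite[Prop.\ 2.1]{HW}.
\end{proof}

\begin{lemma}\label{real}
Let $F$ be the function field of a smooth curve $U$ over $\R$, and assume that $(A,\sigma)$ extends to an Azumaya algebra with involution on $U$. Let $\Omega\subset U(\R)$ be the set of points where it is not split. Then
$\partial:S(F)\to\bigoplus_{y\in\Omega}\Z$
has finitely generated kernel and cokernel. The functions of even order at all points of $\Omega$ have finite image in $F^\times/\Nrd(A^\times)$.
\end{lemma}

\begin{proof}
The index of $A$ is at most $2$, and $I^3F$ is torsion free. So a class in $S(F)$ is determined by its signature at almost all points of $\Omega$, and $f$ is a reduced norm if and only if it is positive at almost all points of $\Omega$. As $\Omega$ has finitely many components, this gives the statements on the kernel and on functions. For two points of the same component there is a function $c$ which changes sign on $\Omega$ at exactly these points. The residues of the forms $\fm{c,-1}$ show that the cokernel is generated by one point from each component.
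\end{proof}

\subsection{Laurent series}

Let $E$ be a completion of a number field. Over $E((t))$, an algebra of exponent $2$ has index at most $2$, so its reduced Whitehead group vanishes. If $E\ne\R$, then $\pf$ is injective on $S(E((t)))$ by \S\ref{pfaff}. If $E$ is archimedean, then $S(E((t)))$ is finitely generated.

\begin{lemma}\label{laurent}
Let $\kappa$ be a number field and let $(A,\sigma)$ be symplectic over $F=\kappa((t))$. Then $S(F)\to\prod_wS(\kappa_w((t)))$ is injective, where $w$ runs through the places of $\kappa$. Moreover $\pf$ is surjective on $S(F)$.
\end{lemma}

\begin{proof}
If the index is at most $2$, this follows from \S\ref{pfaff} and the theorems of Jacobson, Springer and Hasse--Minkowski. Otherwise $D=D_0\otimes(d,t)$ for a quaternion algebra $D_0$ over $\kappa$. Let $\lambda,j$ be the standard generators of $(d,t)$, and put $Z=\kappa(\lambda)$ and $\bar D=D_0\otimes Z$. Then $D$ is the twisted Laurent series ring $\bar D((j))$. Let $\theta$ be the involution which is canonical on $D_0$ and fixes $\lambda$ and $j$.

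By Hensel's lemma, a symmetric element is congruent to its leading term. So every form can be written as $h_1\perp h_2j$, where $h_1$ is hermitian for the canonical involution of $\bar D$, and $h_2$ is hermitian for a unitary involution of $\bar D$ over $\kappa$. Give the basis vectors of $h_1$ degree $0$, those of $h_2$ degree $\frac12$, and $j$ degree $1$. The leading terms of the vectors in a Lagrangian over $\kappa_w((t))$ span a graded totally isotropic submodule of half the rank. Its components of degree $0$ and $\frac12$ are Lagrangians of $h_1$ and $h_2$ over $\kappa_w$. Forms of both kinds satisfy the Hasse principle \cite[Ch.\ 10]{Sc}, which proves the injectivity.

On $Z$ the form $q$ is the norm to $\kappa$. For $a\in\kappa$ and a pure quaternion $b\in D_0$ we have
$$q((a+b\lambda)j)=-t\,(a^2+d\Nrd b).$$
The quaternary form in parentheses represents all elements of $\kappa^\times$ which are positive at the real places where it is definite. At these places $d>0$, so norms from $Z$ take arbitrary signs there. Hence the values of $q$ generate $F^\times$, and $\pf$ is surjective.
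\end{proof}

\section{Approximation}\label{approx}

Let $K=k(C)$, where $C$ is a smooth, projective and geometrically connected curve over a number field $k$, and let $K_v=k_v(C)$ for a place $v$ of $k$. A \emph{test place} $w$ of $K$ is an ordering, or a Krull valuation with finite residue field; here residue characteristic $2$ is allowed. We write $K^w$ for the real closure or the henselization, respectively. Each test place lies over a real or a finite place of $k$.

\begin{lemma}[Kato]\label{kato}
A class in $H^3(K)$ which vanishes over all $K^w$ is zero.
\end{lemma}

\begin{proof}
The map $H^3(K)\to\prod_vH^3(K_v)$ is injective \cite[Thm.\ 0.8]{Ka}. For archimedean $v$, a class in $H^3(K_v)$ is detected by real closures. For finite $v$, it is detected by its residues at the points of codimension one of a regular proper model \cite[Prop.\ 5.2]{Ka}. These residues lie in the Brauer groups of $p$-adic fields and of global function fields, so they are detected by henselizations at valuations with finite residue field. Each of these real closures and henselizations contains some $K^w$.
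\end{proof}

Fix a Brauer class $\alpha$ over $K$. Let $K(\zeta)$ be a finite splitting field of $\alpha$ with $\zeta$ transcendental over $k$, and let $P$ be the minimal polynomial of $\zeta$. After adding a general constant to $\zeta$, we find a closed point $\infty\in C$ at which the coefficients of $P$ are regular, $P(0)$ vanishes, and $P'(0)$ does not. By Hensel's lemma, $\alpha$ is split over the completion at $\infty$. Put
$$U=C-\{\infty\}=\Spec R,\qquad U_v=\Spec R_v,\qquad R_v=R\otimes_kk_v,$$
and choose $0\neq\Delta\in R$ vanishing at all points where $\alpha$ is ramified.

We call $c\in K$ \emph{$n$-small} if the following holds at every test place $w$ with $\alpha_{K^w}\neq0$: if $w$ is a valuation with maximal ideal $\m_w$, then $c\in4^n\m_w$; if $w$ is an ordering, then $|c|<4^{-n}$.

\begin{lemma}\label{small}
Assume that $k$ has a complex place. Suppose that the polynomials $\psi_1,\dots,\psi_n\in R[X_1,\dots,X_r]$ have a common zero $t_v\in R_v^r$ for every $v$. Then the set of $t\in R^r$ such that all $\Delta\psi_j(t)$ are $n$-small is Zariski dense in $K^r$.
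\end{lemma}

\begin{proof}
Choose a finite set of places $\Sigma$, containing the archimedean and the dyadic ones, over whose ring of integers $\O_\Sigma$ everything spreads out as follows. There is a projective model $\mathcal C$ of $C$ with an open subscheme $\Spec\mathcal R$ extending $U$. The ring $\mathcal R$ contains $\Delta$ and the coefficients of the $\psi_j$. The scheme $\mathcal M=\Spec\mathcal R/\Delta$ is finite over $\O_\Sigma$, and $\alpha$ extends to an Azumaya algebra on $\mathcal C-\mathcal M$.

Let $w$ be a test place over $v\notin\Sigma$ with $\alpha_{K^w}\ne0$. A henselian local ring with finite residue field has trivial Brauer group, so the center of $w$ lies on $\mathcal M$. Hence $\Delta\psi_j(t)\in\m_w=4^n\m_w$ for all $t\in\mathcal R^r$.

Now let $v\in\Sigma$. We say that $c\in K$ is bounded on a set of test places over $v$ if there is an integer $b$ such that, at all of them, $|c|\le b$ for $v$ real, or $p^bc$ is integral for $v|p$. We claim that every element of $R$ is bounded on the set of test places over $v$ where $\alpha$ is not split. Take a non-constant $g\in R$ and put $u=1/g$. Then $R$ is integral over $k[g]$, and $\O_{C,\infty}$ is integral over $k[u]_{(u)}$. At test places where $u$ is close enough to $0$, the coefficients of $P$ and $1/P'(0)$ are therefore bounded, and $P(0)$ is as close to $0$ as we wish. At such places $P$ has a root in $K^w$, by Hensel's lemma or the intermediate value theorem, and $\alpha$ is split. So $g$ is bounded on the non-split places, and the claim follows.

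Choose finitely many $k$-linearly independent elements of $\mathcal R$, including $1$, whose $k_v$-span contains the entries of $t_v$ for all $v\in\Sigma$. Let $v_0$ be a complex place. By strong approximation, there is a vector $t$ with entries in their $\O_\Sigma$-span which is arbitrarily close to $t_v$ for all $v\in\Sigma-\{v_0\}$. The elements $\Delta\psi_j(t)$ lie in a fixed finite dimensional subspace of $R$, and their coordinates are arbitrarily close to $0$ at these places. By the claim they are $n$-small, since no test place lies over $v_0$.

For every $b$, the same holds for all vectors in $t+\delta\{0,\dots,b\}^r$ if $0\ne\delta\in\O_\Sigma$ is close enough to $0$ at $\Sigma-\{v_0\}$. This gives the density.
\end{proof}

Let $\mathcal V$ be a finite dimensional $K$-vector space and let $\HH=x_0+\LL$ be a coset of an $R$-lattice $\LL$ in $\mathcal V$. For a closed point $y'$ of $U_v$, let $\O_{y'}\subset K_{y'}$ be the completed local ring and its fraction field. Put
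$$\HH_v=x_0+\LL\otimes_RR_v,\qquad\HH_{y'}=x_0+\LL\otimes_R\O_{y'}.$$
The next lemma is the usual proof of strong approximation for isotropic groups, compare \cite{Ha}.

\begin{lemma}\label{orbit}
Let a $K$-group $G$ act linearly on $\mathcal V$. Assume that there are finitely many $K$-homomorphisms $u_j:\mathbb G_a\to G$ whose images generate $G(K_{y'})$ for all closed points $y'$ of $U_v$. Let $x\in\mathcal V\otimes K_v$. If $G(K_{y'})x$ meets $\HH_{y'}$ for all $y'$, then $G(K_v)x$ meets $\HH_v$.
\end{lemma}

\begin{proof}
For $y'$ outside a finite set $T$, the lattice $\LL\otimes\O_{y'}$ contains $x$ and $x_0$ and is stable under the $u_j(\O_{y'})$. For $y'\in T$ choose $g_{y'}$ with $g_{y'}x\in\HH_{y'}$. Allowing trivial factors, we can write $g_{y'}=\prod_lu_{j_l}(a_{l,y'})$ with the same sequence $(j_l)$ for all $y'\in T$. Since $U_v$ is affine, there are $a_l\in K_v$ which are close to $a_{l,y'}$ for $y'\in T$ and integral at the other points of $U_v$. Then $\prod_lu_{j_l}(a_l)$ maps $x$ into $\HH_v$.
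\end{proof}

For $(A,\sigma)$ hyperbolic and symplectic, the hypothesis on $G$ holds in two cases that we need. For $G=\mathrm{SL}_1(A)$ we use elementary matrices and the vanishing of the reduced Whitehead group over $K_{y'}$. For $G=\mathrm{Sp}(A,\sigma)$ we use the unipotent radicals of the stabilizers of two complementary Lagrangians. These are vector groups, and they generate the rational points over every field because the Kneser--Tits problem has a positive answer in type $C$; see \cite{Gi}.

\section{Proof of Theorems \ref{symp} and \ref{witt}}

We begin with Theorem \ref{symp}, and assume that $\Pic\U=0$. We call $x\in\U^{(1)}$ non-split if $\A(x)$ is not split. If $h\in S(K)$ is unramified, then \eqref{parity} shows that $(\pf h)\cup\alpha$ lies in the finite group $H^3(K)_\U$. Recall that $S(K)$ has index at most $2$ in $W(A,\sigma)$.

If $K$ has positive characteristic, Proposition \ref{local} now shows that $\ker\partial$ is finite. It also shows that $\partial$ is surjective, because a residue is determined by its rank modulo $2$ and every divisor on $\U$ is principal.

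So let $K=k(C)$. For a cubic extension $k'$ of $k$, the Scharlau transfer splits extension of scalars to $Kk'$ on Witt groups \cite{BL}, compatibly with residues on a small model. Hence we can assume that $k$ has a complex place. We use the notation of Section \ref{approx}, and shrink $\U$ so that its generic fiber $U^\circ$ lies in $U[1/\Delta]$.

\subsubsection*{The kernel}

\begin{proposition}\label{hasse}
The map $S(K)\to\prod_vS(K_v)$ is injective.
\end{proposition}

\begin{proof}
Let $\fm s$ be in the kernel. Replacing $A$ by $M_N(A)$, we can assume that $s\in A$. We have to solve
\begin{equation}\label{iso}
\sigma(x)sx=1
\end{equation}
in $A$. There are solutions over all $K_v$, and hence over $K_y$ for all closed points $y\in U$ by Lemma \ref{laurent}.

Let $\Lambda$ be a $\sigma$-stable $R$-order in $A$. Let $T$ be a finite set of closed points of $U$ outside of which $\Lambda$ is Azumaya and $s$ and $\Delta$ are units. For $y\in T$ choose a solution $b_y$ over $K_y$. Let $\HH=x_0+\LL$ be the set of $x\in A$ which are integral outside $T$ and agree with $b_y$ to a high order at each $y\in T$.

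The group $\mathrm{Sp}(A,\sigma)$ acts transitively on the solutions of \eqref{iso} over any field. Each $\HH_{y'}$ contains a solution. If $y'$ lies over $y\in T$, take $b_y$. Otherwise $\fm s$ and $\fm1$ are unimodular and isometric over $K_{y'}$, hence over $\O_{y'}$. By Lemma \ref{orbit}, each $\HH_v$ contains a solution.

Let $l_1,\dots,l_r$ generate $\LL$, and put
$$x(X)=x_0+\sum X_il_i,\qquad z(X)=\sigma(x(X))\,s\,x(X).$$
If the order in the definition of $\HH$ is high enough, then $z(X)-1\in\Delta\Lambda[X]$. The Pfaffian polynomial of $z(X)-1$ is therefore of the form
$$Y^n+\Delta\psi_1(X)Y^{n-1}+\dots+\Delta\psi_n(X),\qquad\psi_j\in R[X].$$
The solution in $\HH_v$ gives a common zero of the $\psi_j$ in $R_v^r$. By Lemma \ref{small} we can choose $t\in R^r$ such that the $\Delta\psi_j(t)$ are $n$-small, and such that $z=z(t)$ is invertible with separable Pfaffian polynomial.

Then $M=K[z]$ is an \'etale algebra of degree $n=\frac12\deg A$. Its centralizer $Q$ is a quaternion algebra over $M$ of class $\alpha_M$, and $\sigma$ restricts to the canonical involution of $Q$. Consider a test place $w$ of a factor $M_i$ of $M$ at which $\alpha$ is not split. Since $z-1$ is a root of the above polynomial, we have $z\in1+4\m_w$ or $|z-1|<\frac12$, respectively. In both cases $z$ is a square in $M_i^w$. Thus $(z)\cup\alpha$ vanishes at all test places of $M_i$, and it is zero by Lemma \ref{kato}. This means that $z$ is a reduced norm from $Q$, say $z=\sigma(a)a$. Then $x(t)a^{-1}$ solves \eqref{iso}.
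\end{proof}

We map an unramified class $h\in S(K)$ to $(\pf h)\cup\alpha\in H^3(K)_\U$ and to its images in $S(K_v)$ for the real places $v$. The image of this map is finitely generated by Lemma \ref{real}, and the map is injective by Propositions \ref{local} and \ref{hasse}. So $\ker\partial$ is finitely generated.

\subsubsection*{The cokernel}

Let $\E$ be the group of triples $(f,\xi,(h_y))$ consisting of
\begin{enumerate}
\itemsep0em
\item[(a)] a function $f\in K^\times$;
\item[(b)] an element $\xi\in\bigoplus_xW(\A(x),\sigma)$ with $\rk\xi_x\equiv\ord_xf\pmod2$ for all non-split $x\in\U^{(1)}$;
\item[(c)] classes $h_y\in S(K_y)$ with Pfaffian $f$, for $y\in U-U^\circ$.
\end{enumerate}
Every $\xi$ occurs in a triple, by $\Pic\U=0$ and Lemma \ref{laurent}.

For a real place $v$, define $\E_v$ in the same way over $K_v$, using the closed points of $U^\circ_v$ in (b) and those of $U_v-U^\circ_v$ in (c), and taking $f$ modulo reduced norms. There are natural maps $\E\to\E_v\leftarrow S(K_v)$. By Lemma \ref{real}, the triples in $\E_v$ with $\xi=0$ form a finitely generated group, and the cokernel of $S(K_v)\to\E_v$ is finitely generated. Let $\E_0\subset\E$ be the subgroup of triples which come from a class $h_v\in S(K_v)$ for every real $v$. Then $\E/\E_0$ is finitely generated, and Theorem \ref{symp} follows from the next proposition.

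\begin{proposition}
If $(f,\xi,(h_y))\in\E_0$, then $\xi$ lies in the image of $\partial$.
\end{proposition}

\begin{proof}
For each non-real place $v$, choose a symmetric element of $A_{K_v}$ with Pfaffian norm $f$, and let $h_v$ be its class. This is possible by Proposition \ref{local} for finite $v$, and by Tsen's theorem for complex $v$. Let $T$ be a finite set of closed points of $U$ which contains $U-U^\circ$, the zeros and poles of $f$, and the points where $\xi$ is non-zero.

We first construct classes $h_y\in S(K_y)$ for $y\in T\cap U^\circ$. If $y$ is split, take $h_y=0$. Otherwise work over the quaternion division algebra at $y$, and choose a form of even rank with residue $\xi_y$. By (b) and \eqref{parity}, its Pfaffian differs from $f$ by an element $c$ of even order. Adding $\fm{c,-1}$ gives a class $h_y$ with residue $\xi_y$ and Pfaffian $f$. At a non-split real point $y'\in U_v$ over $y$, the difference $h_v-h_y$ is unramified with trivial Pfaffian, so its signature is divisible by $4$. For $c\in k(y)^\times$, the form $\fm{c,c,-1,-1}$ is unramified with trivial Pfaffian, and its signature is $-4$ or $0$ according to the sign of $c$. Adding integral multiples of such forms, we arrange that $h_y=h_v$ at all real points $y'$ over $y$.

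Now $h_y=h_v$ in $S(K_{y'})$ for all $y\in T$, all $v$, and all $y'\in U_v$ over $y$. At real points this holds by construction. At the other points it holds because $\pf$ is injective.

For $N$ large, represent $h_y$ and $h_v$ by symmetric elements $b_y\in M_N(A_{K_y})$ and $s_v\in M_N(A_{K_v})$. After a change of basis, their Pfaffian norms are equal to $f$. Let $\HH=s_0+\LL$ be the set of symmetric elements of $M_N(A)$ which are integral outside $T$ and agree with $b_y$ to a high order at each $y\in T$. Let $G=\mathrm{SL}_1(M_N(A))$ act by $s\mapsto xs\sigma(x)$.

We check that $G(K_{y'})s_v$ meets $\HH_{y'}$. If $y'$ lies over $y\in T$, then $s_v$ and $b_y$ are congruent and have the same Pfaffian norm, so they are congruent under $G(K_{y'})$. Otherwise $f$ is a unit at $y'$ and $s_v$ has trivial residue; at non-real points this follows from \eqref{parity}. Hence $s_v=xb\sigma(x)$ with $b$ unimodular. The unit $\Nrd x$ is the reduced norm of a unit of the maximal order, so we can change $b$ to get $\Nrd x=1$.

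By Lemma \ref{orbit}, each $\HH_v$ contains an element of Pfaffian norm $f$. Let $l_1,\dots,l_r$ generate $\LL$. If the order in the definition of $\HH$ is high enough, then all elements of $\HH$ have class $h_y$ at $y\in T$, and
$$\Nrp\Big(s_0+\sum X_il_i\Big)=f\cdot(1+\Delta\psi(X))$$
with $\psi\in R[X]$. The polynomial $\psi$ has a zero in $R_v^r$ for every $v$. Lemma \ref{small} gives an invertible $s\in\HH$ with $\Nrp s=f(1+c)$, where $c$ is $1$-small.

We claim that $\partial\fm s=\xi$. Only non-split points $x$ need to be considered. By the Albert--Brauer--Hasse--Noether theorem, $\A(x)$ remains non-split at some place of the residue field. This place gives a test place $w$ of $K$, compatible with the valuation at $x$, with $\alpha_{K^w}\ne0$. As $c$ is $1$-small, $1+c$ is a unit at $x$.

If the residue field of $x$ has positive characteristic, then $\partial_x\fm s=\xi_x$ because the ranks have the same parity. If $x\in T$, this holds because $\fm s=h_x$. At the remaining points, $s$ is integral and its Pfaffian norm is a unit, so $\partial_x\fm s=0=\xi_x$.
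\end{proof}

\subsubsection*{Proof of Theorem \ref{witt}}

\begin{lemma}\label{chase}
Let $\partial_j:W_j\to R_j$, $1\le j\le4$, be a map of complexes of abelian groups
$$(W_1\to W_2\to W_3\to W_4)\longrightarrow(R_1\to R_2\to R_3\to R_4).$$
Assume that the first complex is exact at $W_3$ and the second at $R_2$. If $\coker\partial_1$, $\ker\partial_2$ and $\ker\partial_4$ are finitely generated, then so is $\ker\partial_3$.
\end{lemma}

\begin{proof}
Put $Y=W_2\times_{R_2}R_1$. By the exactness assumptions, $Y$ surjects onto the kernel of $\ker\partial_3\to\ker\partial_4$. This map vanishes on the image of $W_1$, and the sequence $\ker\partial_2\to Y/W_1\to\coker\partial_1$ is exact.
\end{proof}

Let $\sigma$ be orthogonal and let $L=K(\sqrt d)$ be a field. On a model where $d$ is a unit, the maps in \eqref{five} preserve unimodular forms and commute with scaling by uniformizers. Thus $\partial$ maps the sequence \eqref{five} for $A$ to the sum of the sequences \eqref{five} for the $\A(x)$. Apply Lemma \ref{chase} to the first four and to the last four terms, and use Theorem \ref{symp} over $L$ and over $K$. Calling a Witt group \emph{good} if $\ker\partial$ is finitely generated on all small models, we obtain:
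\begin{enumerate}
\itemsep0em
\item[1)] If $W^+(A,\sigma)$ is good, then the unitary Witt group of $A\otimes L$ is good.
\item[2)] If the unitary and the orthogonal Witt groups of $A\otimes L$ are good, then $W^+(A,\sigma)$ is good.
\end{enumerate}

By Merkurjev's theorem, $[A]$ is a sum of $m$ quaternion symbols. We prove the orthogonal case for all $K$ by induction on $m$. The case $m=0$ is Lemma \ref{split}. Otherwise write $[A]=[A_0]+(d,b)$, where $[A_0]$ is a sum of $m-1$ symbols and $L=K(\sqrt d)$ is a field. The algebras $A\otimes L$ and $A_0\otimes L$ are Brauer equivalent. Their orthogonal Witt group is good by induction over $L$. Their unitary Witt group is good by induction over $K$ and 1) for $A_0$. Now 2) for $A$ completes the induction.

Finally, let $\sigma$ be unitary and let $L$ be the center of $A$. The division algebra representing the odd part of $[A]$ has a unitary involution, and hence a maximal subfield $K'L$ with $[K':K]$ odd. Extension of scalars to $K'$ is injective on Witt groups \cite{BL} and preserves unramified classes. So we can assume that $2[A]=0$. Since $[A]\in H^2(L)$ has trivial corestriction, it comes from $H^2(K)$, and we conclude by 1).
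\qed

\section{Consequences for algebraic groups}

{\it Proof of Theorem \ref{groups}.}
It suffices to treat adjoint groups. These correspond to algebras with involution $(A,\sigma)$ of fixed degree \cite[\S 26]{KMRT}; for inner forms of type $A_n$ the center is $K\times K$. The same correspondence holds over $\O_x$ when $2$ is a unit. For $D_4$, note that a point over $K_x$ of the cubic \'etale algebra attached to the Dynkin diagram extends to $\O_x$. Hence good reduction at $x$ means that $A\otimes K_x$ contains a $\sigma$-stable Azumaya order with \'etale center.

Choose a model $\U$ with $\U^{(1)}\subset V$ and $\Pic\U=0$, on which $n+1$ is invertible in case 2). The center and the Brauer class of $A$ are unramified on $\U$. By purity and the finiteness of \'etale cohomology, there are only finitely many possibilities for $A$ and for the action of $\sigma$ on its center; compare \cite{CRR0}. This settles inner forms of type $A_n$.

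In the other cases fix $A$ and one involution $\sigma_0$ of the given type. Shrink $\U$ so that $(A,\sigma_0)$ extends to an Azumaya algebra $\A$. Any other involution $\sigma$ of this type is adjoint to a form $\fm a$ with $a=\sigma_0(a)\in A^\times$. Suppose that $\sigma$ has good reduction at $x$. Since maximal orders over $\O_x$ are conjugate, $a$ is congruent over $K_x$ to a symmetric element which normalizes $\A\otimes\O_x$. Such an element is a unit times $\pi_x^{n_x}$, and we can take $n_x=0$ for almost all $x$. As $\Pic\U=0$, we can multiply $a$ by an element of $K^\times$ so that $\partial\fm a=0$.

The group $\ker\partial$ is finitely generated by Theorem \ref{witt}. A hermitian form whose signatures vanish at all orderings of $K$ is torsion in the Witt group \cite{LU}. Hence finitely many signatures define a map $\ker\partial\to\Z^r$ with finite kernel. The signatures of $\fm a$ are bounded by the degree of $A$. So only finitely many classes $\fm a$ occur, and by Witt cancellation only finitely many involutions occur up to conjugacy.
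\qed

\medskip

{\it Proof of Corollary \ref{genus}.}
By \cite{CRR2}, there is a finite subset of $V$ outside of which all groups in the genus of $G$ have good reduction. So the genus is finite by Theorem \ref{groups}.

Let $G$ be adjoint and $\xi\in H^1(K,G)$. The twist of $G$ by $\xi$ has good reduction outside a finite subset of $V$. The same holds, with the same subset, for the twist by any class with the same localizations as $\xi$. These twists fall into finitely many isomorphism classes by Theorem \ref{groups}. The map $H^1(K,G)\to H^1(K,\operatorname{Aut}G)$ has finite fibers, and the second statement follows.
\qed

\small
\begin{thebibliography}{99}
\itemsep0em

\bibitem{BL} {\sc E.\ Bayer-Fluckiger, H.W.\ Lenstra}, Forms in odd degree extensions and self-dual normal bases. Amer. J. Math. 112 (1990), 359--373.

\bibitem{BP} {\sc E.\ Bayer-Fluckiger, R.\ Parimala}, Galois cohomology of the classical groups over fields of cohomological dimension $\le2$. Invent. Math. 122 (1995), 195--229.

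\bibitem{BMT} {\sc G.\ Berhuy, M.\ Monsurr\`o, J.-P.\ Tignol}, The discriminant of a symplectic involution. Pacific J. Math. 209 (2003), 201--218.

\bibitem{CRR0} {\sc V.I.\ Chernousov, A.S.\ Rapinchuk, I.A.\ Rapinchuk}, On the size of the genus of a division algebra. Proc. Steklov Inst. Math. 292 (2016), 63--93.

\bibitem{CRR1} {\sc V.I.\ Chernousov, A.S.\ Rapinchuk, I.A.\ Rapinchuk}, Spinor groups with good reduction. Compos. Math. 155 (2019), 484--527.

\bibitem{CRR2} {\sc V.I.\ Chernousov, A.S.\ Rapinchuk, I.A.\ Rapinchuk}, Simple algebraic groups with the same maximal tori, weakly commensurable Zariski-dense subgroups, and good reduction. Adv. Math. 438 (2024).

\bibitem{EKM} {\sc R.\ Elman, N.\ Karpenko, A.\ Merkurjev}, The algebraic and geometric theory of quadratic forms. AMS Colloq. Publ. 56, 2008.

\bibitem{Gi} {\sc P.\ Gille}, Le probl\`eme de Kneser--Tits. S\'eminaire Bourbaki, Ast\'erisque 326 (2009), 39--81.

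\bibitem{Ha} {\sc G.\ Harder}, Halbeinfache Gruppenschemata \"uber Dedekindringen. Invent. Math. 4 (1967), 165--191.

\bibitem{Hu} {\sc Y.\ Hu}, Hasse principle for simply connected groups over function fields of surfaces. J. Ramanujan Math. Soc. 29 (2014); arXiv:1203.1075.

\bibitem{HW} {\sc Y.\ Hu, Z.\ Wu}, On the Rost divisibility of henselian discrete valuation fields of cohomological dimension 3. Ann. K-Theory 5 (2020); arXiv:1904.03635.

\bibitem{Ka} {\sc K.\ Kato}, A Hasse principle for two dimensional global fields. J. Reine Angew. Math. 366 (1986), 142--183.

\bibitem{KMRT} {\sc M.-A.\ Knus, A.\ Merkurjev, M.\ Rost, J.-P.\ Tignol}, The book of involutions. AMS Colloq. Publ. 44, 1998.

\bibitem{La} {\sc D.W.\ Larmour}, A Springer theorem for Hermitian forms. Math. Z. 252 (2006), 459--472.

\bibitem{Lp} {\sc D.B.\ Leep}, The $u$-invariant of $p$-adic function fields. J. Reine Angew. Math. 679 (2013), 65--73.

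\bibitem{Le} {\sc D.W.\ Lewis}, New improved exact sequences of Witt groups. J. Algebra 74 (1982), 206--210.

\bibitem{LU} {\sc D.W.\ Lewis, T.\ Unger}, A local-global principle for algebras with involution and hermitian forms. Math. Z. 244 (2003), 469--477.

\bibitem{Li} {\sc M.\ Lieblich}, The period-index problem for fields of transcendence degree 2. Ann. of Math. 182 (2015), 391--427.

\bibitem{PP} {\sc R.\ Parimala, R.\ Preeti}, Hasse principle for classical groups over function fields of curves over number fields. J. Number Theory 101 (2003), 151--184.

\bibitem{PS} {\sc R.\ Parimala, V.\ Suresh}, Period-index and $u$-invariant questions for function fields over complete discretely valued fields. Invent. Math. 197 (2014), 215--235.

\bibitem{Pr} {\sc R.\ Preeti}, Classification theorems for hermitian forms, the Rost kernel and Hasse principle over fields with $cd_2(k)\le3$. J. Algebra 385 (2013), 294--313.

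\bibitem{RR} {\sc A.S.\ Rapinchuk, I.A.\ Rapinchuk}, Linear algebraic groups with good reduction. Res. Math. Sci. 7 (2020).

\bibitem{R} {\sc I.A.\ Rapinchuk}, Simple algebraic groups with good reduction, the genus problem, and unramified cohomology. arXiv:2611.11631.

\bibitem{Sa} {\sc P.\ Salberger}, Zero-cycles on rational surfaces over number fields. Invent. Math. 91 (1988), 505--524.

\bibitem{Sal} {\sc D.J.\ Saltman}, Division algebras over $p$-adic curves. J. Ramanujan Math. Soc. 12 (1997), 25--47; correction, 13 (1998), 125--129.

\bibitem{Sc} {\sc W.\ Scharlau}, Quadratic and Hermitian forms. Grundlehren Math. Wiss. 270, Springer, 1985.

\bibitem{Sr} {\sc S.\ Srinivasan}, A finiteness theorem for special unitary groups of quaternionic skew-hermitian forms with good reduction. Doc. Math. 25 (2020).

\end{thebibliography}
\end{document}
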